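# The exact worst case for Rademacher tails and for Hoeffding's inequality at large thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large $x$, we determine the largest possible value of $\mathbb P(X\ge x)$ over Rademacher sums $X$ of variance one. It is attained by equal weights, with about $x^6/36$ terms. This solves the problem of Keller and Klein for all large $x$. It also shows that Edelman's conjecture, which is false in general, holds beyond a fixed threshold. In the same range we find the optimal form of Hoeffding's inequality for arbitrary independent bounded variables. There the worst case is a slightly biased binomial law with about $x^6/324$ terms.

## 1. Introduction

For $x>0$ define
$$M(x)=\sup\mathbb P\Big(\sum a_i\varepsilon_i\ge x\Big),\qquad H(x)=\sup\mathbb P\Big(\sum (X_i-\mathbb EX_i)\ge x\Big).$$
The first supremum is over finite sums of independent uniform signs with $\sum a_i^2=1$. The second is over finite families of independent variables, where $X_i$ takes values in an interval of length $2a_i$ and $\sum a_i^2\le1$. Let $\overline\Phi$ be the standard normal tail. The central limit theorem and Hoeffding's inequality [7] give
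$$\overline\Phi(x)\le M(x)\le H(x)\le e^{-x^2/2}.$$

### Previous results

Keller and Klein [9] proved Tomaszewski's conjecture and asked for the function $F(x)=\sup\mathbb P(\sum a_i\varepsilon_i>x)$. Their theorem gives $F=1/4$ on $[1,\sqrt2)$. Hollom and Portier [8], building on Dvořák and Klein [3], determined $F$ for negative $x$. They remarked that determining $F(x)$ for all large $x$ seems "beyond the reach of current techniques".

A conjecture attributed to Edelman states that equal weights suffice in the definition of $M(x)$. Pinelis [12] disproved it, for instance at $x=\sqrt{37/5}$, after Zhubr had disproved a fixed-dimensional version. Pinelis then asked whether a bounded number of distinct weights always suffices. (The preprint [4] announces an equal-weights theorem for mid-quantiles. Its argument assumes that Rademacher sums have unimodal laws, which fails in general, and we do not use it.)

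The best upper bounds for large $x$ that we know of are the following.

- Bentkus and Dzindzalieta [2] proved $M\le c_*\overline\Phi$ with the optimal constant $c_*=3.178\ldots$
- Pinelis [11] proved $M(x)\le(1+14.11/x)\overline\Phi(x)$, confirming a conjecture of Efron.
- After work of Talagrand [14] and Bentkus [1] on the missing factor in Hoeffding's inequalities, Pinelis [10] proved $H\le 5!(e/5)^5\,\overline\Phi=5.699\ldots\overline\Phi$.

### New results

Put
$$b(n,p,x)=\mathbb P\big(\mathrm{Bin}(n,p)\ge np+\tfrac12x\sqrt n\big),$$
so that $b(n,\frac12,x)=\mathbb P(\varepsilon_1+\dots+\varepsilon_n\ge x\sqrt n)$. There is an absolute constant $x_0$ for which the following two theorems hold.

**Theorem 1.** *For every $x\ge x_0$,*
$$M(x)=\max_{n\ge1}b(n,\tfrac12,x).$$
*Every maximising $n$ equals $x^6/36+O(x^5)$, and*
$$M(x)=\big(1+3x^{-2}+O(x^{-4})\big)\overline\Phi(x).$$
*If positive weights $a_i$ attain $M(x)$, then the event $\{\sum a_i\varepsilon_i\ge x\}$ equals $\{\sum_{i\in J}\varepsilon_i\ge x\sqrt{|J|}\}$ for some set $J$ of indices.*

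Since $F(x)=\lim_{y\downarrow x}M(y)$, it follows that
$$F(x)=\max_{n}\mathbb P(\varepsilon_1+\dots+\varepsilon_n>x\sqrt n)\qquad(x\ge x_0).$$

**Theorem 2.** *For every $x\ge x_0$,*
$$H(x)=\max_{n\ge1,\ 0<p<1}b(n,p,x).$$
*Every maximising pair has $n=x^6/324+O(x^5)$, $p=\frac12-3x^{-2}+O(x^{-3})$ and $np+\frac12x\sqrt n\in\mathbb Z$. Moreover*
$$H(x)=\big(1+9x^{-2}+O(x^{-4})\big)\overline\Phi(x).$$
*In every extremal family, the nonzero variables $X_i-\mathbb EX_i$ have a common two-point law.*

By Pinelis's example, Theorem 1 needs some lower bound on $x$. We have not computed $x_0$.

### Method

We tilt the measure, as in [11], and apply the Graham–Vaaler majorant [5] at a bandwidth adapted to the weights. This is related to Prawitz's inequality [13], used in [3, 8, 9]. It gives an expansion of the tail with a nonnegative defect that vanishes for suitable binomial laws (Section 3). A sum that does as well as the best binomial law has a small defect, which forces its rescaled weights to be close to integers (Section 4).

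The rest of the proof makes the comparison exact. Section 5 shows that unit weights beat all other integer weights, and Section 6 shows that perturbing integer weights cannot help. For an "eventually exact" theorem about a different problem, see [15].

**Conventions.** Throughout, $x$ is large. The constants $c,C>0$ may change from line to line, and $o(1)$ is bounded by a function of $x$ that tends to $0$. When a hypothesis contains $O$ or $o$, the bounds in the conclusion depend only on the bounds in the hypothesis. No bound depends on the number of summands. The imaginary unit is $\mathrm i$.

## 2. Coin sums and tilting

From now on a *sign* is any $\pm1$-valued random variable. A *coin sum* is
$$S=\sum a_i(\varepsilon_i-\mu_i),\qquad a_i>0,\quad\sum a_i^2=1,$$
where the $\varepsilon_i$ are independent signs with means $\mu_i\in(-1,1)$. It is *fair* if every $\mu_i$ is zero.

Every centred law on a bounded interval is a mixture of centred laws on at most two points of that interval. Hence the law of each sum in the definition of $H$ is a mixture of laws of sums $\kappa S$, with $0\le\kappa\le1$ and $S$ a coin sum. So $H(x)$ is the supremum of $\mathbb P(S\ge x)$ over coin sums.

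Let $\varepsilon$ be a sign with mean $\mu$. For real $y$,
$$|\mathbb Ee^{\mathrm iy\varepsilon}|\le\exp\big(-\tfrac12(1-\mu^2)\sin^2y\big).\tag{1}$$
Tilting by $e^{u\varepsilon}$ changes the mean to
$$\nu(\mu,u)=\frac{\mu+\tanh u}{1+\mu\tanh u}=\tanh(\operatorname{artanh}\mu+u).$$
The function $\Lambda_\mu(u)=\log\mathbb Ee^{u(\varepsilon-\mu)}$ satisfies
$$\Lambda_\mu''=1-g_0,\qquad\Lambda_\mu'=u(1-g_1),\qquad\Lambda_\mu=u^2(\tfrac12-g_2),\tag{2}$$
where
$$g_0=\nu(\mu,u)^2,\qquad g_1=\int_0^1\nu(\mu,ru)^2\,dr,\qquad g_2=\int_0^1(1-r)\nu(\mu,ru)^2\,dr.$$
These formulas also hold for complex $|u|\le1/2$. In that range $g_2=Q+O((\mu^2+|u|^2)^2)$, where $Q$ is the positive definite form
$$Q(\mu,u)=\frac{\mu^2}2+\frac{\mu u}3+\frac{u^2}{12}=\frac12\Big(\mu+\frac u3\Big)^2+\frac{u^2}{36}.\tag{3}$$
For all $u\ge0$,
$$g_0,g_1,g_2\le C\min(1,\mu^2+u^2),\qquad g_2\ge c\min(1,\mu^2+u^2).\tag{4}$$
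The upper bounds follow from $|\nu|\le\min(1,|\mu|+u)$. For the lower bound, $|\operatorname{artanh}\mu+ru|\ge\max(|\mu|,u)/8$ on a subset of $r\in[0,\frac12]$ of measure at least $\frac14$.

Given a coin sum, write
$$u_i=xa_i,\qquad \nu_i=\nu(\mu_i,u_i),\qquad\langle g\rangle=\sum a_i^2g(\mu_i,u_i).$$
Let $d\widetilde{\mathbb P}=e^{xS}d\mathbb P/\mathbb Ee^{xS}$. Under $\widetilde{\mathbb P}$ the signs are independent with means $\nu_i$. The variable $Y=S-x$ then has mean $\theta=-x\langle g_1\rangle$ and variance $\sigma^2=1-\langle g_0\rangle$. With $f(y)=e^{-xy}\mathbf 1_{y\ge0}$,
$$\mathbb P(S\ge x)=e^{-x^2/2-x^2\langle g_2\rangle}\,\widetilde{\mathbb E}f(Y).\tag{5}$$
We also write
$$I=x\sqrt{2\pi}\,e^{x^2/2}\,\overline\Phi(x)=x\int_0^\infty e^{-xy-y^2/2}\,dy=1+O(x^{-2}).$$

**Lemma 3.** *If $\mathbb P(S\ge x)\ge\overline\Phi(x)$, then*
$$\langle\mu^2+u^2\rangle=O(x^{-4}).\tag{6}$$

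*Proof.* Put $\gamma=\langle g_2\rangle$. Since $f\le1$, (5) gives $x^2\gamma=O(\log x)$. By (4), $\sigma^2=1-O(\gamma)$ and $\sum u_i^2\min(1,u_i^2)\le Cx^2\gamma$. Hence $\max u_i^2\le1+Cx^2\gamma$, and
$$\langle u\rangle^2\le\langle u^2\rangle\le C(1+x^2\gamma)\gamma.$$
The function $f$ has total variation $2$, so the Berry–Esseen inequality gives
$$\widetilde{\mathbb E}f(Y)\le\frac1{x\sigma\sqrt{2\pi}}+C\sum a_i^3.$$
As $\sum a_i^3=\langle u\rangle/x$, the hypothesis and (5) imply $x^2\gamma\le C(x^{-2}+\gamma+\langle u\rangle)$. The right side is $o(1)$. Therefore $\langle u\rangle\le C\sqrt\gamma$, and the same inequality now gives $\gamma=O(x^{-4})$. In particular every $u_i\le1$, and (4) gives (6). ∎

## 3. An expansion with a nonnegative defect

Define
$$A(w)=\frac w{1-e^{-w}},\qquad K(y)=\Big(\frac{\sin\pi y}{\pi y}\Big)^2,\qquad\omega(y)=\begin{cases}1,&y<0,\\ \min(y,1),&y\ge0.\end{cases}$$
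The majorant in the next lemma is due to Graham and Vaaler [5]. We include a proof because we need the pointwise lower bound. Fourier transforms are taken with the kernel $e^{-\mathrm i\xi y}$.

**Lemma 4.** *For $0<\tau\le1$ there is a continuous integrable function $B_\tau$, with Fourier transform supported in $[-2\pi,2\pi]$, such that $\Delta_\tau(y)=B_\tau(y)-e^{-\tau y}\mathbf 1_{y\ge0}$ vanishes on $\mathbb Z$ and*
$$cK\omega\le\Delta_\tau\le K,\qquad\int\Delta_\tau=\frac{A(\tau)-1}\tau.$$

*Proof.* Put $r(y)=y^{-2}-\tau/y$, $\Sigma(y)=\sum_{n\ge0}e^{-\tau n}r(y-n)$ and
$$B_\tau(y)=\frac{\sin^2\pi y}{\pi^2}\Big(\Sigma(y)+\frac{A(\tau)}y\Big).$$
This is an entire function of exponential type at most $2\pi$, and $B_\tau(0)=1$.

For $y<0$, termwise integration gives $\Sigma(y)=\int_0^\infty A(\tau+w)e^{yw}dw$. For $\Re y>0$,
$$\Sigma(y)=\frac{\pi^2e^{-\tau y}}{\sin^2\pi y}-\int_0^\infty A(\tau-w)e^{-yw}\,dw.$$
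Indeed, both sides have the same principal parts, and both satisfy $\Sigma(y+1)-e^{-\tau}\Sigma(y)=r(y+1)$. Their difference times $e^{\tau y}$ therefore extends to a $1$-periodic entire function. It tends to $0$ as $|\Im y|\to\infty$, so it vanishes.

Thus, for real $y\ne0$,
$$\Delta_\tau(y)=\frac{\sin^2\pi y}{\pi^2}\int_0^\infty\big|A(\tau-w\operatorname{sgn}y)-A(\tau)\big|\,e^{-|y|w}\,dw.$$
The derivative $A'$ increases from $0$ to $1$ on $\mathbb R$, and $A'(0)=1/2$. So the absolute value is at most $w$. It is at least $w/2$ for $y<0$, and at least $c\min(w,1)$ for $y>0$. This proves the pointwise bounds. The Paley–Wiener theorem gives the support, and Poisson summation gives $\int B_\tau=\sum_{n\ge0}e^{-\tau n}$. ∎

Assume (6), and put $\bar\mu=\langle\mu\rangle$ and $\bar u=\langle u\rangle$. Both are $O(x^{-2})$. Also
$$\sum a_i^4=O(x^{-6}),\qquad\max a_i=O(x^{-3/2}),\qquad1-\sigma^2=\sum a_i^2\nu_i^2=O(x^{-4}),\qquad\theta=O(x^{-3}).\tag{7}$$
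Define
$$h=\sigma^{-2}\sum(1-\nu_i^2)a_i^3,\qquad d(y)=\Delta_{2xh}\Big(\frac y{2h}\Big),\qquad D=x\sqrt{2\pi}\;\widetilde{\mathbb E}\,d(Y)\ge0.$$
We call $D$ the *defect*. By (7), $xh=\bar u+O(x^{-9/2})$, so $h=O(x^{-3})$. Finally, let
$$\Gamma=g_2+x^{-2}(g_1-\tfrac12g_0).$$

**Proposition 5.** *Under (6),*
$$\frac{\mathbb P(S\ge x)}{\overline\Phi(x)}=e^{-x^2\langle\Gamma\rangle}\Big(1+\frac{A(2\bar u)-1}I\Big)-(1+o(1))D+O(x^{-9/2}).$$

*Proof.* Let $\phi(\xi)=\widetilde{\mathbb E}e^{\mathrm i\xi Y}$. By (1),
$$|\phi|\le e^{-q/2},\qquad q(\xi)=\sum(1-\nu_i^2)\sin^2(a_i\xi).$$
Use $|\sin y|\ge|y|(1-|y|/\pi)_+$, and then Jensen's inequality with weights $(1-\nu_i^2)a_i^2/\sigma^2$. For $|\xi|\le\pi/h$ this gives
$$q(\xi)\ge\sigma^2\xi^2(1-h|\xi|/\pi)^2\ge c\min(|\xi|,\pi/h-|\xi|)^2.\tag{8}$$

Let $Z$ be normal with mean $\theta$ and variance $\sigma^2$, and let $\phi_Z$ be its characteristic function. By (7) and Cauchy–Schwarz, $\sum a_i^3|\nu_i|=O(x^{-5})$. So for $|\xi|\le x$, Taylor's formula gives
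$$\log\phi(\xi)=\mathrm i\theta\xi-\tfrac12\sigma^2\xi^2+O(x^{-5}|\xi|^3+x^{-6}\xi^4).$$
Using (8) for $|\xi|>x$, we obtain
$$|\phi(\xi)-\phi_Z(\xi)|\le Cx^{-5}e^{-c\xi^2}\qquad(|\xi|\le\pi/(2h)).\tag{9}$$

The Fourier transform of $f+d$ is $O(1/x)$ and vanishes for $|\xi|\ge\pi/h$. Since $d(y)\le C\min(1,h^2/y^2)$,
$$\int d(y)\min(1,|y|)\,dy\le Ch^2\log(1/h)=O(x^{-6}\log x).\tag{10}$$
Suppose $|\xi|=\pi/h-r$ with $0\le r\le\pi/(2h)$. Compare the transform at $\xi$ with its zero value at the nearer endpoint. By (10) and $\hat f(\xi)=(x+\mathrm i\xi)^{-1}$,
$$|\hat f(\xi)+\hat d(\xi)|\le C(1+r)x^{-6}\log x.$$
In this range $|\phi|+|\phi_Z|\le2e^{-cr^2}$, by (8). Fourier inversion and (9) now give
$$\widetilde{\mathbb E}(f+d)(Y)=\mathbb E(f+d)(Z)+O(x^{-6}\log x).$$

Uniformly in $y$, the density of $Z$ is
$$(2\pi)^{-1/2}e^{-y^2/2}\big(1+\theta y+\tfrac12(1-\sigma^2)(1-y^2)\big)+O(x^{-6}).$$
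Integrating against $f$ gives
$$x\sqrt{2\pi}\,\mathbb Ef(Z)=I-\langle g_1-\tfrac12g_0\rangle+O(x^{-6}).$$
By (10) and Lemma 4,
$$x\sqrt{2\pi}\,\mathbb E\,d(Z)=A(2xh)-1+O(x^{-5}\log x).$$
Insert these estimates in (5), and use $\langle g_1-\frac12g_0\rangle=O(x^{-4})$ and $xh=\bar u+O(x^{-9/2})$. ∎

Put
$$\Psi(\mu,u)=e^{-x^2\Gamma(\mu,u)}\Big(1+\frac{A(2u)-1}I\Big),\qquad\mathcal V=\big\langle(\mu-\bar\mu)^2+(u-\bar u)^2\big\rangle.$$
For $\mu,u=O(x^{-2})$,
$$\Psi(\mu,u)=1+u-x^2Q(\mu,u)+O(x^{-4}),\qquad\nabla\Psi=O(1).\tag{11}$$

For $z_0=(\bar\mu,\bar u)$ and all $z\in[-1,1]\times[0,1]$,
$$g_2(z)-g_2(z_0)-\nabla g_2(z_0)\cdot(z-z_0)\ge c|z-z_0|^2.$$
In a small fixed neighbourhood of the origin this holds because the Hessian is positive definite. Outside that neighbourhood the left side is at least $c-o(1)$, by (4). The same inequality holds for $\Gamma$, since $\Gamma-g_2$ has Hessian $O(x^{-2})$ on the rectangle. Averaging gives $\langle\Gamma\rangle\ge\Gamma(\bar\mu,\bar u)+c\mathcal V$. Hence, under (6),
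$$\frac{\mathbb P(S\ge x)}{\overline\Phi(x)}\le\Psi(\bar\mu,\bar u)-cx^2\mathcal V-cD+O(x^{-9/2}).\tag{12}$$

Define
$$M^*(x)=\sup_nb(n,\tfrac12,x),\qquad H^*(x)=\sup_{n,p}b(n,p,x).$$
A *fair competitor* is a fair coin sum with $\mathbb P(S\ge x)\ge M^*(x)$. A *general competitor* is a coin sum with $\mathbb P(S\ge x)\ge H^*(x)$. Both kinds satisfy (6), by Lemma 3 and the central limit theorem.

**Proposition 6.** *The suprema $M^*$ and $H^*$ are attained, and*
$$M^*/\overline\Phi=1+3x^{-2}+O(x^{-4}),\qquad H^*/\overline\Phi=1+9x^{-2}+O(x^{-4}).$$
*A fair competitor has $\bar u=6x^{-2}+O(x^{-3})$. A general competitor has $(\bar\mu,\bar u)=(-6,18)x^{-2}+O(x^{-3})$. Competitors of either kind satisfy*
$$h\asymp x^{-3},\quad\sum a_i^2(a_i-h)^2=O(h^2/x^2),\quad\sum a_i^2(\mu_i-\bar\mu)^2=o(h^2),\quad\widetilde{\mathbb E}\,d(Y)=O(h/x^2).\tag{13}$$

*Proof.* Consider a coin sum with $n$ equal weights and common mean $\mu$, where $\mu$ and $u=x/\sqrt n$ are $O(x^{-2})$. Suppose it has an atom at $x$. Then $h=n^{-1/2}$ and $Y\in2h\mathbb Z$, so $D=0$. By Proposition 5,
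$$b\big(n,\tfrac{1+\mu}2,x\big)/\overline\Phi(x)=\Psi(\mu,u)+O(x^{-9/2}).\tag{14}$$

Given any $\mu=O(x^{-2})$ and $u\asymp x^{-2}$, take $n=\lceil x^2/u^2\rceil$ and change $\mu$ by $O(1/n)$ to place an atom at $x$. By (11) and (14),
$$H^*(x)/\overline\Phi(x)\ge\Psi(\mu,u)-O(x^{-9/2}).\tag{15}$$
The choice $(\mu,u)=(-6,18)x^{-2}$ gives the stated lower bound for $H^*$.

For $M^*$, let $m=\lfloor x^4/6\rfloor$, and let $n$ be the largest integer with $n\le m^2/x^2$ and $n\equiv m\pmod2$. Then $x'=m/\sqrt n$ satisfies $0\le x'-x=O(x^{-5})$, so $\overline\Phi(x')/\overline\Phi(x)=1+O(x^{-4})$. Applying (14) at $x'$ gives the stated lower bound for $M^*$.

Now use (11), (12) and the identities
$$u-x^2Q(0,u)=\frac3{x^2}-\frac{x^2}{12}\Big(u-\frac6{x^2}\Big)^2,$$
$$u-x^2Q(\mu,u)=\frac9{x^2}-\frac{x^2}{36}\Big(u-\frac{18}{x^2}\Big)^2-\frac{x^2}2\Big(\mu+\frac u3\Big)^2.$$
They give the upper bounds for $M^*$ and $H^*$. For competitors they give the location of $(\bar\mu,\bar u)$, together with $x^2\mathcal V+D=O(x^{-4})$. For a general competitor, comparing (12) with (15) at $(\bar\mu,\bar u)$ improves the bound on $\mathcal V$ to $O(x^{-13/2})$. These estimates imply (13), whose third assertion is trivial in the fair case.

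Finally, (12) shows that $b(n,p,x)\ge(1+x^{-2})\overline\Phi(x)$ forces $n=O(x^6)$. Since $b$ is upper semicontinuous in $p\in[0,1]$ and vanishes at the endpoints, both suprema are attained. ∎

## 4. Competitors lie close to a lattice

**Proposition 7.** *For every competitor there are $L=(1+o(1))/h$, integers $k_i\ge0$ and reals $\delta_i$ such that*
$$La_i=k_i+\delta_i,\qquad\sum k_i\delta_i=0,\qquad V:=\sum\delta_i^2=o(1).$$
*With $N=\sum k_i^2$, they satisfy*
$$N\asymp x^6,\qquad\#\{i:k_i=1\}\ge N/2,\qquad\max k_i=O(x^{3/2}),\qquad\max_{k_i\ge1}|\mu_i|=o(1),\tag{16}$$
$$\sum k_i^2(\mu_i^2+x^{-4}k_i^2)=O(x^2).\tag{17}$$

*Proof.* Lemma 4 gives $K(y/8)(1-\cos2\pi y)\le CK(y)\min(1,y^2)\le C\Delta_\tau(y)$. So by (13),
$$\widetilde{\mathbb E}\Big[K\Big(\frac Y{16h}\Big)\Big(1-\cos\frac{\pi Y}h\Big)\Big]=o(h).$$
We have
$$K\Big(\frac Y{16h}\Big)=\frac{8h}\pi\int\Big(1-\frac{8h|\xi|}\pi\Big)_+e^{\mathrm i\xi Y}\,d\xi.$$
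By (9), its tilted expectation is $\frac{8h}\pi(\sqrt{2\pi}+o(1))$. Multiplication by the cosine shifts the frequency by $\pm\pi/h$. Therefore, with $\mathcal J=\{\xi:|h\xi-\pi|\le\pi/8\}$,
$$\int_{\mathcal J}e^{-q/2}\ge\int_{\mathcal J}|\phi|\ge\sqrt{2\pi}-o(1).\tag{18}$$

For $0\le\xi\le2\pi/h$, (7) and (13) give
$$q''(\xi)=2\sum(1-\nu_i^2)a_i^2\cos(2a_i\xi)=2\cos(2h\xi)+O(1/x).$$
Integrating, $hq'(\xi)=\sin(2h\xi)+O(1/x)$. So $q''\ge1$ on $\mathcal J$, and $q$ has its minimum over $\mathcal J$ at a point $\xi_*=(\pi+O(1/x))/h$. Moreover $q''=2+o(1)$ within distance $x$ of $\xi_*$. The left side of (18) therefore equals $e^{-q(\xi_*)/2}(\sqrt{2\pi}+o(1))$, and so $q(\xi_*)=o(1)$.

Put $w_i=a_i\xi_*/\pi$, and let $k_i$ be a nearest integer. By (13), $\sum w_i^2(\mu_i-\bar\mu)^2=o(1)$. This has two consequences: $\max_{k_i\ge1}|\mu_i|=o(1)$, and the indices with $|\mu_i|>1/2$ contribute $o(1)$ to $\sum w_i^2$. The other indices have $1-\nu_i^2\ge1/2$, so they contribute $O(q(\xi_*))$ to $\sum(w_i-k_i)^2$. Hence $\|w-k\|_2=o(1)$ and $N=(1+o(1))h^{-2}$.

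Also by (13), $\sum w_i^2(w_i-1)^2=o(N)$. Thus the indices with $k_i\ne1$ contribute $o(N)$ to $\sum w_i^2$, and $(1-o(1))N$ indices have $k_i=1$. Since $k_i\le2w_i\le Cx^3a_i$, the bound on $\max k_i$ and (17) follow from (6) and (7).

Finally, define $L$ by $La=Nw/(w\cdot k)$. Then $(La-k)\cdot k=0$. As $w\cdot k=N+o(\sqrt N)$, we have $\|La-w\|_2=o(1)$. ∎

## 5. Sums with integer weights

In this section $T=\sum k_i(\varepsilon_i-\mu_i)$ is any centred sum of independent signs with integer weights $k_i\ge0$ satisfying (16). It takes values in a coset of $2\mathbb Z$. Let $m=x\sqrt N+O(1)$ belong to this coset.

Let $\mathbb P_\lambda$ be the measure tilted by $e^{\lambda T}$. By (2) and (16), there is
$$\lambda=(1+o(1))x/\sqrt N\asymp x^{-2}$$
with $\mathbb E_\lambda T=m$. Under $\mathbb P_\lambda$, the signs with $k_i\ge1$ have means $o(1)$.

Put $\chi(\xi)=\mathbb E_\lambda e^{\mathrm i\xi(T-m)}$. Applying (1) to the unit weights, and Taylor's formula to all the weights, gives
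$$|\chi(\xi)|\le e^{-cN\xi^2}\quad(|\xi|\le\pi/2),\qquad\chi(\zeta/\sqrt N)=e^{-\zeta^2/2}+o(1)\quad(\zeta\text{ bounded}).\tag{19}$$
By Fourier inversion on $[-\pi/2,\pi/2]$, uniformly in $j\in\mathbb Z$,
$$\mathbb P_\lambda(T=m+2j)=\sqrt{2/(\pi N)}\,\big(e^{-2j^2/N}+o(1)\big).\tag{20}$$
Multiply by $e^{-2\lambda j}$ and sum over $j\ge0$. Since $1/\lambda=o(\sqrt N)$, we get
$$\mathbb P(T=m)=(2+o(1))\lambda\,\mathbb P(T\ge m).\tag{21}$$

**Lemma 8.** *Let $p=\frac12(1+N^{-1}\sum k_i\mu_i)$ and $r=Np+m/2$. Then $r\in\mathbb Z$ and*
$$\mathbb P(T\ge m)\le\mathbb P(\mathrm{Bin}(N,p)\ge r).$$
*Equality requires that all nonzero $k_i$ equal $1$ and that the corresponding $\mu_i$ coincide.*

*Proof.* We use two operations. Each replaces a part $X$ of $\sum k_i\varepsilon_i$ by a new independent variable $X'$.

(a) $X=k\varepsilon$, where $k\ge2$ and $\mathbb E\varepsilon=\mu$. Then $X'$ is a sum of $k^2$ independent signs of mean $\mu/k$.

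(b) $X$ is a sum of two signs of weight $1$ with means $\mu\ne\mu'$. Then $X'$ is a sum of two independent signs of mean $(\mu+\mu')/2$. This step goes back to Hoeffding [6].

Both operations preserve $N$, $p$ and the bounds in (16). They also preserve the coset, because $k^2\equiv k\pmod2$. We claim that both strictly increase $\mathbb P(T\ge m)$.

Put $z=\lambda+\mathrm i\xi$ and $\psi(z)=\mathbb Ee^{zX'}-\mathbb Ee^{zX}$. Expanding a geometric series shows that
$$\mathbb P(T\ge m)=\frac1\pi\int_{-\pi/2}^{\pi/2}\frac{\mathbb Ee^{z(T-m)}}{1-e^{-2z}}\,d\xi.$$
So the change in this probability is a positive multiple of
$$\int_{-\pi/2}^{\pi/2}\chi_1(\xi)\frac{\psi(z)}{1-e^{-2z}}\,d\xi,\qquad\chi_1(\xi)=\mathbb E_\lambda e^{\mathrm i\xi(T-X-m)}.\tag{22}$$
The function $\chi_1$ also satisfies (19), since $|X|=o(\sqrt N)$ and at most two unit weights were removed.

Write $\xi=\zeta/\sqrt N$. Then $|z-\lambda|\le C\lambda|\zeta|/x$ and $|1-e^{-2z}|\ge\lambda$. It suffices to find $\kappa>0$ such that
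$$\psi(z)=(1+o(1))\kappa\ \text{ for bounded }\zeta,\qquad|\psi(z)|\le C\kappa(1+|\zeta|)^4\ \text{ throughout}.$$
Indeed, (22) then equals $(1+o(1))\kappa\sqrt{2\pi/N}/(2\lambda)>0$.

In case (b), $\psi(z)=\frac14(\mu-\mu')^2\sinh^2z$. Take $\kappa=\frac14(\mu-\mu')^2\lambda^2$.

In case (a), put $v=kz$. For $|v|\le1/2$, (2) and (3) give
$$\log\frac{\mathbb Ee^{zX'}}{\mathbb Ee^{zX}}=v^2\big[g_2(\mu,v)-g_2(\mu/k,v/k)\big]=v^2\big[(1-k^{-2})Q(\mu,v)+O((\mu^2+|v|^2)^2)\big].$$
Both moment generating functions have modulus at most $2$ on the line $\Re z=\lambda$. Hence $|\psi(z)|\le C|v|^2(\mu^2+|v|^2)$ on the whole line. Since $\mu$ and $k\lambda$ are $o(1)$ and $Q$ is positive definite, we may take $\kappa=(1-k^{-2})(k\lambda)^2Q(\mu,k\lambda)$. This proves the claim.

Apply (a) until all nonzero weights equal $1$. Then maximise $\mathbb P(T\ge m)$ over the $N$ means, keeping their sum fixed and keeping each between their current minimum and maximum. A maximum exists by compactness, and by (b) it has equal means. At that point $T=2(\mathrm{Bin}(N,p)-Np)$ in law, which proves the lemma. ∎

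Write $\mathbb P_*$ and $\mathbb E_*$ for probability and expectation conditioned on $T=m$.

**Lemma 9.** *Assume also (17). Let $U=\sum\gamma_i(\varepsilon_i-\mu_i)$, where $\sum\gamma_i^2=1$, $\sum k_i\gamma_i=0$ and $\max_{\gamma_i\ne0}|\mu_i|=o(1)$. Then:*

1. *$\mathbb E[\cosh(U/4);\,T=m+2j]\le Ce^{-2\lambda j}\,\mathbb P(T=m)$ for all $j\in\mathbb Z$.*
2. *$\mathbb E_*U=o(1)$, $\mathbb E_*U^2=1+o(1)$ and $\mathbb E_*U^4=O(1)$.*
3. *$\mathbb P_*(U\ge c)\ge c$ and $\mathbb P_*(U\le-c)\ge c$.*

*Proof.* By (2) and orthogonality, $\mathbb E_\lambda U=-\lambda\sum\gamma_ik_ig_1(\mu_i,\lambda k_i)$. This is $O(1/x)$, by Cauchy–Schwarz, (4) and (17). By independence, $\mathbb E_\lambda U^2=1+o(1)$, $\mathbb E_\lambda U^4=O(1)$ and $\mathbb E_\lambda e^{|U|/4}=O(1)$.

For complex $|z|\le1/4$, put $\chi(\xi,z)=\mathbb E_\lambda e^{\mathrm i\xi(T-m)+zU}$. Tilt further by $e^{(\Re z)U}$ and apply (1). Since $\sin^2(\xi+y)\ge\frac12\sin^2\xi-y^2$, for $|\xi|\le\pi/2$ we get
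$$|\chi(\xi,z)|\le C\exp\Big(-c\sum_{k_i=1}\sin^2(\xi+\gamma_i\Im z)\Big)\le Ce^{-cN\xi^2}.\tag{23}$$
Fourier inversion gives $\mathbb E_\lambda[e^{\pm U/4};T=m+2j]\le C/\sqrt N$. Undoing the tilt and using (20) proves part 1.

Now let $\xi=\zeta/\sqrt N$ with $\zeta$ bounded. For $|v|+|v'|\le1/2$, (2) gives
$$\Lambda_\nu(v+v')-\Lambda_\nu(v)-\Lambda_\nu(v')=vv'\big(1+O(\nu^2+|v|^2+|v'|^2)\big).$$
Apply this with $\nu=\mathbb E_\lambda\varepsilon_i$, $v=\mathrm ik_i\xi$ and $v'=z\gamma_i$, and sum over $i$. The main terms sum to zero by orthogonality. The errors sum to $o(1)$, because $\sum|k_i\xi\gamma_i|=O(1)$ and $\max k_i|\xi|=o(1)$. Thus
$$\chi(\xi,z)=(1+o(1))\chi(\xi)\,\mathbb E_\lambda e^{zU}.$$
With (19), (20), (23) and Fourier inversion, this yields $\mathbb E_*e^{zU}=\mathbb E_\lambda e^{zU}+o(1)$, uniformly for $|z|\le1/4$. Cauchy's estimates give part 2.

Part 2 and Hölder's inequality give $\mathbb E_*|U|\ge c$. So the positive and negative parts of $U$ both have conditional mean at least $c$. The Paley–Zygmund inequality gives part 3. ∎

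## 6. The exact comparison

Let $S$ be a competitor of either kind, and apply Proposition 7. Put
$$T=\sum k_i(\varepsilon_i-\mu_i),\qquad W=\sum\delta_i(\varepsilon_i-\mu_i),\qquad t=xL=x\sqrt{N+V}.$$
Then $\{S\ge x\}=\{T+W\ge t\}$ and $0\le t-x\sqrt N=o(1)$. Let $m$ be a point of the coset of $T$ nearest to $t$, and put $s=m-t\in[-1,1]$. Define the gain and loss events
$$\mathcal G=\{T<m,\ T+W\ge t\},\qquad\mathcal L=\{T\ge m,\ T+W<t\},$$
so that
$$\mathbb P(S\ge x)=\mathbb P(T\ge m)+\mathbb P(\mathcal G)-\mathbb P(\mathcal L).\tag{24}$$

Split $W=W_0+W_1$ according to whether $k_i=0$ or $k_i\ge1$, and put $V_1=\sum_{k_i\ge1}\delta_i^2$. The variable $W_0$ is independent of $(T,W_1)$. If $V_1>0$, Lemma 9 applies to $W_1/\sqrt{V_1}$. In particular, $\mathbb E_*W^2=o(1)$.

We first transfer the bound on the defect to the level $T=m$. By (2) and (17),
$$\log\mathbb Ee^{\lambda(T-m)}=\tfrac12\lambda^2N-\lambda m-o(1)\ge-\frac{m^2}{2N}-o(1)=-\frac{x^2}2+o(1).$$
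So (20) gives $\mathbb P(T=m)\ge che^{-x^2/2}$.

On the event $\{T=m,\ |W|\le\frac12\}$ we have $Y=(W+s)/L$ and $|Y/(2h)|\le4/5$. There $d(Y)\ge c\,\omega(W+s)$ by Lemma 4, and $d\widetilde{\mathbb P}/d\mathbb P\ge\frac12e^{x^2/2}$. The last estimate in (13) therefore gives
$$\mathbb E_*\big[\omega(W+s);\,|W|\le\tfrac12\big]=O(x^{-2}).\tag{25}$$
Since $\omega(y)\ge\min(|y|,1)$ and $\mathbb E_*W^2=o(1)$, it follows that $s=o(1)$.

### Proof of Theorem 1

Let $S$ be a fair competitor. If $V>0$, Lemma 9 now applies to $W/\sqrt V$ as well. Hence each of the events
$$\{-\tfrac12\le W\le0\},\qquad\{c\sqrt V\le W\le\tfrac12\}$$
has $\mathbb P_*$-probability at least $c$. This is trivially true if $V=0$. If $s<0$, then $\omega(W+s)=1$ on the first event, contradicting (25). So $s\ge0$. The second event and (25) then bound $\sqrt V$. We obtain
$$m\ge t\ge x\sqrt N,\qquad V=O(x^{-4}).\tag{26}$$

Let $\mathcal G_0=\mathcal G\cap\{T\ge-m\}$ and $\mathcal L_0=\mathcal L\cap\{T=m\}$. The map $\varepsilon\mapsto-\varepsilon$ sends $\mathcal G\setminus\mathcal G_0$ injectively into $\mathcal L\setminus\mathcal L_0$. We will show that
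$$\mathbb P(\mathcal G_0)\le\tfrac12\mathbb P(\mathcal L_0).\tag{27}$$
Both probabilities may be extremely small, so we compare them by a coupling.

Obtain $\varepsilon'$ from $\varepsilon$ by reversing each sign independently with probability $3/4$. Let $T'$ and $W'$ be the corresponding sums. The pair $(\varepsilon,\varepsilon')$ is exchangeable, and $\mathbb E[\varepsilon'\mid\varepsilon]=-\varepsilon/2$. By Hoeffding's inequality and (26),
$$\mathbb P\big(|W'+\tfrac12W|\ge\tfrac14\bigm|\varepsilon\big)\le\eta,\qquad\mathbb P\big(|W+\tfrac12W'|\ge\tfrac14\bigm|\varepsilon'\big)\le\eta,\qquad\eta=2e^{-cx^4}.\tag{28}$$

Whenever $|T(\varepsilon)|\le m$, we also have
$$\mathbb P(T'=m\mid\varepsilon)\ge e^{-Cx^2}.\tag{29}$$
To see this, choose a set $J$ of at least $N/4$ indices with $k_i=1$ on which $\varepsilon$ is constant. Given $\varepsilon$, the part of $T'$ outside $J$ is within $2\sqrt N$ of its mean with probability at least $3/4$. In that case, $T'=m$ requires $\sum_{i\in J}\varepsilon_i'$ to take one prescribed value. This value has the correct parity and lies within $3m/2+2\sqrt N=O(x\sqrt N)$ of the mean. By Stirling's formula its probability is at least $cN^{-1/2}e^{-Cx^2}$, which proves (29).

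Consider the event
$$\mathcal E=\{\varepsilon\in\mathcal G_0,\ T'=m,\ |W'+\tfrac12W|<\tfrac14\}.$$
On $\mathcal E$ we have $W\ge2-s\ge1$. So $W'<-\frac14<-s$, which means $\varepsilon'\in\mathcal L_0$. We also have $W+\frac12W'\ge\frac34W-\frac18\ge\frac14$. Condition first on $\varepsilon$ and then on $\varepsilon'$. By (28) and (29),
$$(e^{-Cx^2}-\eta)\,\mathbb P(\mathcal G_0)\le\mathbb P(\mathcal E)\le\eta\,\mathbb P(\mathcal L_0).$$
This proves (27).

Now (24), Lemma 8 and (26) give
$$\mathbb P(S\ge x)+\tfrac12\mathbb P(\mathcal L_0)\le\mathbb P(T\ge m)\le b(N,\tfrac12,x)\le M^*(x).$$
Hence $M(x)=M^*(x)$, and Proposition 6 gives the asymptotic statements.

Since $S$ is a competitor, equality holds throughout. So every $k_i$ is $0$ or $1$, and $\mathcal L_0$ and $\mathcal G_0$ are empty. Suppose $\mathcal G$ contained a point with $T<-m$, and change its minus signs to plus signs one at a time. Then $S$ increases, while $T$ rises to $N$ in steps of at most $2$, so we would pass through $\mathcal G_0$. Thus $\mathcal G$ is empty, and by (24) so is $\mathcal L$. Therefore $\{S\ge x\}=\{T\ge m\}=\{T\ge x\sqrt N\}$. ∎

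### Proof of Theorem 2

Let $S$ be a general competitor, and put
$$\rho=|s|+\mathbb E|W_0|+\sqrt{V_1}=o(1),\qquad v_0=\mathbb EW_0^2.$$
If $\rho=0$, the terms $o(\rho)$ below are zero. The summands of $W_0$ are uniformly $o(1)$, so $\mathbb EW_0^4\le3v_0^2+o(v_0)=o(v_0)$. Hölder's inequality gives $v_0^3\le(\mathbb E|W_0|)^2\,\mathbb EW_0^4$, and hence $v_0=o(\mathbb E|W_0|)$. Thus
$$s^2+v_0+V_1=o(\rho).\tag{30}$$

*The gain.* By independence and the smallness of the summands, $\mathbb E\cosh(2W_0)-1\le Cv_0$. If $V_1>0$, then $\cosh(2W_1)-1\le64V_1\cosh(U/4)$, where $U=W_1/\sqrt{V_1}$. By convexity of $\cosh$ and Lemma 9(1),
$$\mathbb E[\cosh W-1;\,T=m-2j]\le C(v_0+V_1)e^{2\lambda j}\,\mathbb P(T=m).$$
On $\mathcal G\cap\{T=m-2j\}$, where $j\ge1$, we have $W\ge2j-s\ge j$. Therefore
$$\mathbb P(\mathcal G)\le C(v_0+V_1)\,\mathbb P(T=m)\sum_{j\ge1}\frac{e^{2\lambda j}}{\cosh j-1}=o(\rho)\,\mathbb P(T=m).\tag{31}$$

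*The loss.* Let $R=W+s$. By Lemma 9 and (30), $\mathbb E_*R=s+o(\rho)$ and $\mathbb E_*R^2=o(\rho)$. By Jensen's inequality, independence and Lemma 9,
$$2\,\mathbb E_*|R|\ge\mathbb E_*|R-\mathbb E_*R|\ge\max\big(\mathbb E|W_0|,\ c\sqrt{V_1}\big).$$
Together with $\mathbb E_*|R|\ge|s|-o(\rho)$, this gives $\mathbb E_*|R|\ge c\rho$. For every real $y$, $\mathbf 1_{y<0}\ge\frac12(|y|-y)-y^2$. Hence
$$\frac{\mathbb P(\mathcal L)}{\mathbb P(T=m)}\ge\mathbb P_*(R<0)\ge c\rho-\frac s2.\tag{32}$$
Combining (21), (24), (31) and (32), we get
$$\mathbb P(S\ge x)\le e^{\lambda(s-c\rho)}\,\mathbb P(T\ge m).\tag{33}$$

*Adjusting the bias.* Take $p$ and $r$ from Lemma 8, and put $\beta(y)=\mathbb P(\mathrm{Bin}(N,y)\ge r)$. Let $p'=p+s/(2N)$. Then $r=Np'+t/2$ and $t\ge x\sqrt N$, so $\beta(p')\le b(N,p',x)$.

For $y$ between $p$ and $p'$, apply (21) to a centred sum of $N$ signs of mean $2y-1$. This gives
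$$\frac{\beta'(y)}{\beta(y)}=\frac ry\cdot\frac{\mathbb P(\mathrm{Bin}(N,y)=r)}{\beta(y)}=(2+o(1))\lambda N.$$
So $\beta(p')=\beta(p)\exp(\lambda s+o(\lambda\rho))$. By (33) and Lemma 8,
$$\mathbb P(S\ge x)\le e^{-c\lambda\rho}\,b(N,p',x)\le H^*(x).$$
Hence $H(x)=H^*(x)$, and Proposition 6 gives the asymptotic statements.

Since $S$ is a competitor, $\rho=0$ and equality holds in Lemma 8. So $S$ has equal weights, equal means and an atom at $x$. The atom gives the integrality statement.

Finally, take any extremal family $(X_i)$. Almost every component $\kappa S$ of the mixture in Section 2 is extremal. Each such $S$ is a general competitor, so it has an atom at $x$, which forces $\kappa=1$. Thus every $X_i$ is supported on the endpoints of its interval. The centred sum is then itself a general competitor, and so its nonzero summands have a common two-point law. ∎

## References

1. V. Bentkus, On Hoeffding's inequalities, *Ann. Probab.* 32 (2004), 1650–1673.
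2. V. Bentkus and D. Dzindzalieta, A tight Gaussian bound for weighted sums of Rademacher random variables, *Bernoulli* 21 (2015); arXiv:1307.3451.
3. V. Dvořák and O. Klein, Probability mass of Rademacher sums beyond one standard deviation, *SIAM J. Discrete Math.* 36 (2022), 2393–2410.
4. D. Edelman, Worst-case nonparametric bounds for the Student T-statistic, arXiv:2508.13226.
5. S. W. Graham and J. D. Vaaler, A class of extremal functions for the Fourier transform, *Trans. Amer. Math. Soc.* 265 (1981), 283–302.
6. W. Hoeffding, On the distribution of the number of successes in independent trials, *Ann. Math. Statist.* 27 (1956), 713–721.
7. W. Hoeffding, Probability inequalities for sums of bounded random variables, *J. Amer. Statist. Assoc.* 58 (1963), 13–30.
8. L. Hollom and J. Portier, Tight lower bounds for anti-concentration of Rademacher sums and Tomaszewski's counterpart problem, arXiv:2306.07811.
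9. N. Keller and O. Klein, Proof of Tomaszewski's conjecture on randomly signed sums, *Adv. Math.* 407 (2022); arXiv:2006.16834.
10. I. Pinelis, On normal domination of (super)martingales, *Electron. J. Probab.* 11 (2006); arXiv:math/0512382.
11. I. Pinelis, An asymptotically Gaussian bound on the Rademacher tails, *Electron. J. Probab.* 17 (2012), no. 35.
12. I. Pinelis, On the supremum of the tails of normalized sums of independent Rademacher random variables, *Statist. Probab. Lett.* 99 (2015); arXiv:1204.1761.
13. H. Prawitz, Limits for a distribution, if the characteristic function is given in a finite domain, *Skand. Aktuarietidskr.* (1972), 138–154.
14. M. Talagrand, The missing factor in Hoeffding's inequalities, *Ann. Inst. H. Poincaré Probab. Statist.* 31 (1995), 689–702.
15. *The Berry–Esseen constant conjecture is eventually true*, arXiv:2609.06358 (2026).
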